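\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}

\title{Conjugacy of Bernoulli shifts on UHF algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every countably infinite group $G$, we prove that two Bernoulli
shifts of $G$ on the same UHF algebra are conjugate whenever their bases
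are $\cZ$-stable, for instance infinite dimensional UHF algebras.
For amenable $G$, it follows that entropy is a complete conjugacy
invariant for the Bernoulli shifts on a given UHF algebra whose bases
have finite nuclear dimension.
This is a $C^*$-algebraic counterpart of Ornstein's isomorphism theorem.
We deduce it from an absorption theorem that holds for all unital
separable $\cZ$-stable bases.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In \cite{KM}, T. Katsura and H. Matui classified the uniformly outer
$\Z^2$-actions on UHF algebras up to cocycle conjugacy.
Their theorem implies that all Bernoulli shifts of $\Z^2$ on a given UHF
algebra are cocycle conjugate.
Here we ask when the cocycle can be dispensed with, and we prove an
isomorphism theorem for Bernoulli shifts of arbitrary countably infinite
groups.

Cocycle conjugacy is by now well understood for amenable groups.
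The paper \cite{KM} followed work of A. Kishimoto (\cite{K}) and
H. Nakamura (\cite{N}), and uniqueness theorems for larger classes of
groups were obtained by Matui (\cite{M}) and G. Szab\'o (\cite{Sz}).
J. Gabe and Szab\'o classified amenable outer actions on Kirchberg
algebras (\cite{GS}), and a recent preprint of E. Gardella treats the
stably finite case (\cite{Ga}).
These results do not decide conjugacy.
Nor do they apply to an action of a non-amenable group on a UHF algebra,
since such an action is never amenable; see \cite{GL} for the complexity
of that situation.
The model for a conjugacy theorem is D. Ornstein's theorem that
Bernoulli shifts of equal entropy, finite or infinite, are isomorphic
(\cite{O1},\cite{O2}).
Its extension to all countably infinite groups was completed by
B. Seward (\cite{Se}).
For the shifts of the hyperfinite II$_1$ factor introduced by A. Connes
and E. St\o rmer (\cite{CS}), the corresponding theorem is a recent
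result of R. Nicoara and S. Popa (\cite{NP}).
Topological dynamics has no such theorem, because a compact space $X$ is
recovered from the shift on $X^G$ as the set of fixed points.

We show that an Ornstein type theorem does hold in the norm topology for
UHF algebras.
Let $G$ be a countably infinite group, let $\sigma^A$ be the Bernoulli
shift on $A^{\otimes G}$, and let $\cZ$ be the Jiang-Su algebra.
Our main theorem states that if $A$ is unital, separable and
$\cZ$-stable, and if a UHF algebra $D$ of infinite type embeds unitally
into $A^{\otimes G}$, then $\sigma^A$ is conjugate to
$\sigma^{A\otimes D}$ (Theorem \ref{main1}).
Consequently $D$ carries, up to conjugacy, exactly one Bernoulli shift of
$G$ with $\cZ$-stable base (Theorem \ref{main2}).
For example, the pairwise non-isomorphic bases
\[ M_2\otimes M_{3^\infty},\qquad M_4\otimes M_{3^\infty},\qquad
M_{2^\infty}\otimes M_3,\qquad M_6\otimes\cZ \]
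give conjugate actions.
As far as we know, this is new for $G=\Z$, and for general non-amenable
$G$ even cocycle conjugacy was unknown.
For amenable $G$ we obtain a classification by entropy which also
includes matrix bases (Theorem \ref{main3}).
We do not treat infinite dimensional bases that fail to be $\cZ$-stable,
or matrix bases over non-amenable groups.

The sections are arranged as follows.
Section 2 fixes notation and contains an intertwining lemma.
This lemma reduces the problem to finding a copy of $M_p$ in
$(A\otimes D)^{\otimes G}$ which has commuting translates, is close to
$A^{\otimes G}$, and almost commutes, jointly with its translates, with
a given finite subset of $A$.
The obstacle is $K$-theoretical: the unit of $A$ may have too little
divisibility to provide a new copy of $M_p$ at every site.
In Section 3 we construct many commuting matrix algebras, all but $k$ of
which are locally within $O(k^{-1/2})$ of an algebra whose unit is not
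divisible by their size.
In Section 4 we combine a large number of such algebras into one at each
site.
The main point is that their errors can be made to anticommute, so that
they do not accumulate.
This provides the required copy of $M_p$ outside a sparse set of sites.
Section 5 fills in the remaining sites, using the small amount of
divisibility that $A^{\otimes G}$ does have.
The classification theorems are proved in Section 6.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

Throughout, $G$ is a countably infinite group.
Tensor products of $C^*$-algebras are minimal, and embeddings are unital.
The matrix units of $M_p$ are $e_{ab}$, $0\leq a,b\leq p-1$.
UHF algebras are infinite dimensional, and a UHF algebra $D$ is of
infinite type if $D\cong D\otimes D$.
We write $x^{(i)}$ for the element $x$ placed in the $i$-th factor of a
tensor product.
We say that an element does not \emph{involve} a tensor factor if it lies
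in the tensor product of the other factors.

\begin{df}
For a unital $C^*$-algebra $A$, the Bernoulli shift with base $A$ is the
action $\sigma^A$ of $G$ on $A^{\otimes G}$ given by
$\sigma^A_g(a^{(h)})=a^{(gh)}$.
Two actions are conjugate if there is an equivariant isomorphism between
the underlying $C^*$-algebras.
\end{df}

We identify $(A\otimes B)^{\otimes G}$ with
$A^{\otimes G}\otimes B^{\otimes G}$.
Elements of $A^{\otimes X}$ are said to be supported in $X\subset G$.
A family $(x_v)_{v\in G}$ is equivariant if $\sigma^A_g(x_v)=x_{gv}$.
Suppose that $X$ is finite and $(u_v)_{v\in G}$ are commuting unitaries
with $u_v$ supported in $vX$.
Then $\prod_v\Ad u_v$ is an automorphism, because a finitely supported
element commutes with all but finitely many $u_v$.
It commutes with the shift if the family is equivariant.

We use the dimension drop algebras
\[ Z_{m,n}=\{f\in C([0,1],M_m\otimes M_n)\mid
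f(0)\in M_m\otimes1,\ f(1)\in1\otimes M_n\}. \]
If $m$ and $n$ are coprime, then $Z_{m,n}$ embeds into $\cZ$.
Moreover, $\cZ\cong\cZ\otimes\cZ\cong\cZ^{\otimes\N}$, and every UHF
algebra $A$ is $\cZ$-stable, that is, $A\cong A\otimes\cZ$
(\cite{JS},\cite{R2}).
We also need the stability of matrix units, which goes back to
\cite{Gl}.

\begin{lem}\label{stable}
For $p\in\N$ and $\delta>0$ there is $\delta'>0$ with the following
property.
If $C_0\subset C$ is a unital inclusion and $\psi:M_p\to C$ is an
embedding with $\dist(\psi(x),C_0)\leq\delta'\|x\|$ for all $x$, then
there is an embedding $\psi':M_p\to C_0$ with $\|\psi-\psi'\|\leq\delta$.
Also, for unital $C^*$-algebras $C_\nu$, an embedding of $M_p$ into
$\prod_\nu C_\nu/\bigoplus_\nu C_\nu$ is represented by embeddings into
$C_\nu$ for large $\nu$.
\end{lem}

Let $F$ be the flip on $\C^p\otimes\C^p$.
The one-parameter group
\[ F_s=\exp\bigl(\pi\sqrt{-1}\,s(1-F)/2\bigr) \]
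satisfies $F_1=F$.
It allows us to interpolate between commuting copies of $M_p$.

\begin{lem}\label{join}
There are embeddings $h_u:M_p\to M_p^{\otimes m}$, depending continuously
on $u\in[0,\infty)^m\setminus\{0\}$, such that $h_u(x)$ does not involve
the $i$-th factor when $u_i=0$.
\end{lem}
\begin{proof}
For $m=1$ take the identity.
For $u=(u',u_m)$ with $u'\neq0$, put
\[ h_u(x)=(h_{u'}\otimes\id)(F_s(x\otimes1)F_s^*),\qquad
s=u_m/(u_1+\dots+u_m), \]
and put $h_u(x)=1\otimes x$ if $u'=0$.
Continuity at $u'=0$ holds because $s$ tends to $1$ there and
$h_{u'}\otimes\id$ is unital and contractive.
\end{proof}

The next lemma is the usual greedy construction of Sidon sets.

\begin{lem}\label{Sidon}
There are subsets $\Lambda\subset G$ of any given finite cardinality
such that $|v\Lambda\cap w\Lambda|\leq3$ whenever $v\neq w$.
\end{lem}
\begin{proof}
Choose the elements one at a time, each outside $XX^{-1}X$, where $X$ is
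the set chosen so far.
Fix $g\neq1$ and consider pairs $(a,b)\in\Lambda^2$ with $a=gb$.
Two such pairs cannot have four distinct entries, since the entry chosen
last would be of the form $xy^{-1}z$ in the other three.
So if $(a,b)$ is one such pair, the only other candidates are $(ga,a)$
and $(b,g^{-1}b)$.
\end{proof}

Finally we record the one-sided Elliott intertwining argument
(cf.\ \cite[Proposition 2.3.5]{R1}), with equivariant automorphisms in
place of inner ones.

\begin{lem}\label{intertwine}
Let $G$ act on a separable $C^*$-algebra $\mathcal{B}$ and let
$\mathcal{A}\subset\mathcal{B}$ be an invariant $C^*$-subalgebra.
Suppose that for all finite sets $\mathcal{F}\subset\mathcal{A}$,
$\mathcal{G}\subset\mathcal{B}$ and all $\ep>0$, there is an equivariant
automorphism $\Theta$ of $\mathcal{B}$ such that
\[ \|\Theta(a)-a\|<\ep\quad(a\in\mathcal{F}),\qquad
\dist(\Theta(b),\mathcal{A})<\ep\quad(b\in\mathcal{G}). \]
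Then the actions on $\mathcal{A}$ and $\mathcal{B}$ are conjugate.
\end{lem}
\begin{proof}
Take dense sequences $(a_i)$ in $\mathcal{A}$ and $(b_i)$ in
$\mathcal{B}$, and put $\Psi_0=\id$.
Inductively choose equivariant automorphisms $\Theta_n$ and elements
$a_{n,i}\in\mathcal{A}$ such that
\[ \|\Theta_n\Psi_{n-1}^{-1}(b_i)-a_{n,i}\|<2^{-n}\qquad(i\leq n), \]
and such that $\Theta_n$ moves $a_i$ ($i\leq n$) and $a_{m,i}$
($i\leq m<n$) by less than $2^{-n}$.
Put $\Psi_n=\Psi_{n-1}\Theta_n^{-1}$.
On $\mathcal{A}$ the maps $\Psi_n$ converge pointwise to an equivariant
isometric $*$-homomorphism $\Psi$.
It is onto, because $\|\Psi(a_{n,i})-b_i\|\leq2^{1-n}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Almost commuting projections}

This section concerns finitely many commuting matrix algebras.
What matters is that the estimates do not depend on their number.
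We start with a telescoping device familiar from stable uniqueness
theorems (see \cite{DE}).

\begin{lem}\label{telescope}
Let $C_0\subset C$ be a unital inclusion, let $(Q_s)$ be a continuous
path of projections in $C_0$ from $Q$ to $Q'$, and let $\eta>0$.
There are $r\in\N$ and $V\in M_{r+1}(C_0)$ such that
$VV^*=Q\oplus1_r$, $V^*V=1_r\oplus Q'$ and
\[ \|[V,y\otimes1]\|\leq2\sup_s\|[Q_s,y]\|+\eta\|y\|\qquad(y\in C). \]
\end{lem}
\begin{proof}
Choose points $Q=E_0,E_1,\dots,E_r=Q'$ on the path and unitaries
$u_j\in C_0$ with $\|u_j-1\|\leq\eta/2$ and $u_jE_ju_j^*=E_{j+1}$.
Put
\[ V=\sum_{j=0}^rE_j\otimes e_{jj}
+\sum_{j=0}^{r-1}u_j(1-E_j)\otimes e_{j+1,j}. \]
The two identities follow from $E_{j+1}u_j(1-E_j)=0$.
For the inequality, estimate the diagonal and the subdiagonal separately.
\end{proof}

\begin{df}
Let $I$ be a finite set.
An $I$-graded space is a finite dimensional Hilbert space $K$ with
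commuting self-adjoint operators $N_i$ ($i\in I$) whose eigenvalues are
non-negative integers.
An operator $x\in\BB(K)$ has degree $\mu\in\Z^I$ if $[N_i,x]=\mu_ix$ for
all $i$.
We put
\[ \chi_K(\zeta)=\Tr\bigl(\zeta^{\sum_iN_i}\bigr)\in\Z[\zeta]. \]
A tensor product of two such spaces is graded by
$N_i\otimes1+1\otimes N_i$.
\end{df}

The canonical basis of $\Z^I$ is denoted by $(\xi_i)$.
Given $q\geq2$, we grade $R=(\C^q)^{\otimes I}$ by
$N_i=(1-e_{00})^{(i)}$.

In the next proposition, (4) and (5) say that the $i$-th copy of $M_q$ is
close to $\BB(K)\otimes1$ away from the region $t_i=1$.
The proof uses the Julg-Valette operator \cite{JV} of a product of
intervals.
The dimension-free commutator estimate for such operators is the one
behind the Bott-Dirac operator of \cite{HK} and the signed hypercube of
\cite{H}.

\begin{prop}\label{sparse}
There is a universal constant $c>0$ with the following property.
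Let $q\geq2$, $1\leq k<|I|$ and $\eta>0$.
Then there are an $I$-graded space $K$ and, for $i\in I$, embeddings
$\rho_i:M_q\to\BB(K\otimes R)$, linear contractions
$\tilde\rho_i:M_q\to\BB(K)$, and positive contractions
$t_i\in\BB(K\otimes R)$ and $\tilde t_i,\tilde d_i\in\BB(K)$ satisfying
the following for all $i,j\in I$ and all contractions $x\in M_q$.
\begin{enumerate}
\item $\chi_K(\zeta)-1$ is divisible by $1+(q-1)\zeta$ in $\Z[\zeta]$.
\item $t_i$, $\tilde t_i$ and $\tilde d_i$ have degree $0$, while
$\rho_i(e_{10})$ and $\tilde\rho_i(e_{10})$ have degree $\xi_i$.
\item The $\rho_i$ have pairwise commuting ranges.
The $t_i$ commute with each other and with all these ranges, and each
point of their joint spectrum has at most $k$ non-zero coordinates.
\item The operators $t_i-\tilde t_i\otimes1$,
$\tilde d_i(1-\tilde t_i)$, $[\tilde t_j,\tilde d_i]$ and
$[\tilde t_j,\tilde\rho_i(x)]$ have norm less than $\eta$.
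\item $\|\rho_i(x)-\tilde\rho_i(x)\otimes1-\tilde d_i\otimes x^{(i)}\|
\leq c/\sqrt{k}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $l$ be a large integer, to be specified below.
Let $H$ have the orthonormal basis $\delta_{j,a}$, where
$0\leq j\leq2l+1$, $0\leq a\leq q-1$ and $(j,a)\neq(2l+1,0)$.
Thus
\[ H=(\C^{2l+1}\otimes\C^q)\oplus\C^{q-1}. \]
Let $d$ be the projection onto the last summand, and put
$\lambda(x)=(1\otimes x)\oplus0$ for $x\in M_q$.
Define diagonal operators by
\[ N\delta_{j,a}=\min(a,1)\delta_{j,a},\qquad
\gamma\delta_{j,a}=(-1)^j\delta_{j,a},\qquad
\tau\delta_{j,a}=\frac{j}{2l+1}\delta_{j,a}. \]
Let $b$ annihilate $\delta_{0,0}$ and exchange the other basis vectors in
pairs:
\[ \delta_{2j-1,0}\leftrightarrow\delta_{2j,0}\quad(1\leq j\leq l),\qquad
\delta_{2j,a}\leftrightarrow\delta_{2j+1,a}\quad(0\leq j\leq l,\ a\neq0). \]
Then $b$ is self-adjoint, commutes with $N$ and anticommutes with
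$\gamma$, and $b^2$ is the projection onto $\delta_{0,0}^\perp$.
Moreover
\[ \|[b,\tau]\|=\frac1{2l+1},\qquad\Tr(\gamma\zeta^N)=1. \]

We indicate by a subscript $i$ the corresponding operators on the $i$-th
factor of $H^{\otimes I}$, which is thereby $I$-graded.
Order $I$ and put
\[ \Gamma=\prod_i\gamma_i,\qquad P_\pm=\frac{1\pm\Gamma}2,\qquad
J=\sum_i\Bigl(\prod_{j<i}\gamma_j\Bigr)b_i. \]
The summands of $J$ anticommute, so $J^2=\sum_ib_i^2$ counts the factors
of a basis vector that differ from $\delta_{0,0}$.
If $y$ acts on the $i$-th factor (and possibly on an auxiliary space) and
commutes with $\gamma_i$, then
\begin{equation}\label{Jcomm}
\|[J,y]\|=\|[b_i,y]\|\leq2\|y\|.
\end{equation}

Fix once and for all a smooth odd function $\theta_0:\R\to\R$ equal to
$\pi$ on $[1,\infty)$.
Let $\theta_1$ be another such function which vanishes on
$[0,\sqrt{1-1/k}\,]$.
For $s\in[0,1]$ put $\theta_s=(1-s)\theta_0+s\theta_1$ and
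\[ P_s=\frac12\Bigl(1+\Gamma
\exp\bigl(\sqrt{-1}\,\theta_s(J/\sqrt k)\bigr)\Bigr). \]
Since $\Gamma$ anticommutes with $J$, the operator $P_s$ is the conjugate
of $P_+$ by $\exp(-\sqrt{-1}\,\theta_s(J/\sqrt k)/2)$, a unitary of
degree $0$.
The projection $P_1$ is diagonal: it equals $P_+$ where $J^2<k$ and $P_-$
elsewhere.
The functions $1+\exp(\sqrt{-1}\,\theta_s)$ are smooth and supported in
$[-1,1]$.
Fourier inversion therefore gives
\begin{equation}\label{Pcomm}
\|[P_0,y]\|\leq\frac{c_0}{\sqrt k}\|[J,y]\|,\qquad
\|[P_s,y]\|\leq c_k\|[J,y]\|
\end{equation}
for $y$ commuting with $\Gamma$, where $c_0$ is universal and $c_k$
depends only on $k$.
We choose $l$ so large that $\|[P_s,\tau_i]\|<\eta/3$ for all $s$ and
$i$.

Let $H'\subset H^{\otimes I}$ be the sum of those joint eigenspaces of
the $\tau_i$ on which at most $k$ of them are non-zero.
The self-adjoint operator $P_s-P_-$ is supported where $J^2<k$, hence in
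$H'$.
So $H'$ is invariant under $P_s$, and
\[ \chi_{P_0H'}(\zeta)-\chi_{P_-H'}(\zeta)
=\Tr\bigl((P_0-P_-)\zeta^{\sum N_i}\bigr)
=\Tr\bigl(\Gamma\zeta^{\sum N_i}\bigr)=1. \]
On each of the joint eigenspaces forming $H'$, the operator $\Gamma$ is
scalar, and some $\tau_i$ is zero because $k<|I|$.
Such an eigenspace has a tensor factor $\C^q$, whose polynomial is
$1+(q-1)\zeta$.
Hence this polynomial divides both $\chi_{H'}$ and $\chi_{P_-H'}$.
It follows that (1) holds for
\[ K=P_0H'\oplus(H')^{\oplus r}, \]
whatever the value of $r$.

On $H\otimes\C^q$ consider the unitary $(1\otimes F_s)\oplus1$, where
$F_s$ acts on $\C^q\otimes\C^q$.
Let $U_s$ be its tensor power on $H^{\otimes I}\otimes R$.
It has degree $0$ and commutes with the $\tau_i$, so it preserves
$H'\otimes R$.
From now on all operators are restricted to this space.
Put
\[ \pi_i(x)=U_1(1\otimes x^{(i)})U_1^*
=\lambda_i(x)\otimes1+d_i\otimes x^{(i)}. \]
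These are commuting embeddings of $M_q$ which commute with the $\tau_j$.
Define a path of projections of degree $0$ by
\[ Q_s=\begin{cases}U_s(P_0\otimes1)U_s^*&0\leq s\leq1\\
U_1(P_{s-1}\otimes1)U_1^*&1\leq s\leq2.\end{cases} \]
For $s\leq1$, applying \eqref{Jcomm} and \eqref{Pcomm} to
$y=U_{1-s}(1\otimes x^{(i)})U_{1-s}^*$ gives
$\|[Q_s,\pi_i(x)]\|\leq2c_0/\sqrt k$.
For $s\geq1$ this commutator is zero.
We also have $\|[Q_s,\tau_i\otimes1]\|<\eta/3$ for all $s$, and $Q_2$
commutes with $\tau_i\otimes1$.

Apply Lemma \ref{telescope}, with error $\min(\eta/3,1/\sqrt k)$ and with
$C_0$ the algebra of operators of degree $0$.
We obtain $r$ and a partial isometry $V$ of degree $0$ with
$VV^*=E\otimes1$, where $E$ is the projection of $(H')^{\oplus(r+1)}$
onto $K$.
Using the same symbols for diagonal amplifications, define
\[ \rho_i(x)=V\pi_i(x)V^*,\qquad t_i=V(\tau_i\otimes1)V^*, \]
\[ \tilde\rho_i(x)=E\lambda_i(x)E,\qquad
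\tilde t_i=E\tau_iE,\qquad\tilde d_i=Ed_iE. \]
Then (2) is clear.
The projection $V^*V=1_r\oplus Q_2$ commutes with all $\pi_i(x)$ and
$\tau_i\otimes1$, which gives (3).
For any $y$ we have
\[ \|VyV^*-(E\otimes1)y(E\otimes1)\|\leq\|[V,y]\|. \]
This gives (5) with $c=4c_0+1$, as well as the first estimate in (4).
The rest of (4) follows from $\|[E,\tau_i]\|<\eta/3$, since
$d_i(1-\tau_i)=0$ and $\tau_j$ commutes with $d_i$ and $\lambda_i(x)$.
\end{proof}

As a first application, we spread a copy of $M_p$ over many tensor factors
so thinly that it almost commutes with each of them.

\begin{prop}\label{spread}
For $p\geq2$ and $\mu>0$ there are $m\in\N$ and an embedding
$\psi:M_p\to\cZ\otimes M_p^{\otimes m}$ such that
$\|[\psi(y),1\otimes x^{(i)}]\|\leq\mu$ for all contractions
$x,y\in M_p$ and all $i$.
\end{prop}
\begin{proof}
Choose $m\geq2$ with $3p^2c/\sqrt{m-1}\leq\mu$.
Apply Proposition \ref{sparse} with $q=p$, $I=\{1,\dots,m\}$, $k=m-1$ and
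$\eta=1/\nu$ for each $\nu\in\N$.
Regard the resulting sequences of operators as elements of
\[ \mathcal{Q}=\prod_\nu\BB(K_\nu\otimes R)\Big/
\bigoplus_\nu\BB(K_\nu\otimes R). \]
In $\mathcal{Q}$ we have $t_i=\tilde t_i\otimes1$.
Hence the $t_i$ commute with $1\otimes\BB(R)$, and their joint spectrum
lies in $Y=\{t\in[0,1]^m\mid\min_it_i=0\}$.
This yields a unital $*$-homomorphism $C(Y,\BB(R))\to\mathcal{Q}$, whose
range commutes with $\tilde\rho_i(x)\otimes1$ and $\tilde d_i\otimes1$.

Let $\psi_0(y)$ be the image of the function
$t\mapsto h_{(1-t_1,\dots,1-t_m)}(y)$ from Lemma \ref{join}.
The commutator of this function with $x^{(i)}$ vanishes where $t_i=1$.
Since $(\tilde d_i\otimes1)(1-t_i)=0$ in $\mathcal{Q}$, the element
$\psi_0(y)$ commutes with $\tilde d_i\otimes x^{(i)}$.
Thus $\|[\psi_0(y),\rho_i(x)]\|\leq2c/\sqrt{m-1}$.

By Lemma \ref{stable}, for some large $\nu$ there is an embedding
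$\psi_1:M_p\to\BB(K_\nu\otimes R)$ satisfying the same estimate with $3c$
in place of $2c$.
Put $n=\dim K_\nu=\chi_{K_\nu}(1)$, so that $n\equiv1$ modulo $p$.
Identify $\BB(K_\nu\otimes R)$ with $M_n\otimes M_p^{\otimes m}$ in such a
way that $\rho_i(x)$ becomes $1\otimes x^{(i)}$.
Then
\[ \psi(y)(s)=(\id\otimes\psi_1)(F_s(y\otimes1)F_s^*) \]
defines an embedding into
$Z_{p,n}\otimes M_p^{\otimes m}\subset\cZ\otimes M_p^{\otimes m}$.
Each value has the form $\sum_{a,b}e_{ab}\otimes\psi_1(y_{ab})$ with
$\|y_{ab}\|\leq1$, and the required estimate follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Anticommuting errors}

In this section we fix $p\geq2$, $k\geq1$ and a finite set
$\Omega\subset G$ with $L=|\Omega|>k$.
We use the objects given by Proposition \ref{sparse} for $I=\Omega$, a
small $\eta>0$, and $q=2$, whatever the value of $p$.
We place a copy of $K\otimes R$ at each $g\in G$ and assign its
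$\omega$-th matrix algebra to $v=g\omega$.
The $L$ algebras assigned to $v$ will be combined linearly, after a
Jordan-Wigner transformation has made them anticommute.
To pass from $M_2$ to $M_p$, we attach to a vector of degree $j$ a word of
length $j$ in $p-1$ letters.
This device comes from the $su(N)$ XX chain \cite{MM} and the
paraparticles of \cite{WH}.
We use it separately for each $v$.

For an $\Omega$-graded space $V$ with joint eigenspaces $V_\mu$, put
\[ V^\sharp=\bigoplus_\mu V_\mu\otimes
\bigotimes_{\omega\in\Omega}(\C^{p-1})^{\otimes\mu_\omega}. \]
A basis vector of $V^\sharp$ consists of a basis vector of some $V_\mu$
and, for each $\omega$, a word of length $\mu_\omega$ in the letters
$1,\dots,p-1$.
We have $\dim R^\sharp=p^L$, and $n=\dim K^\sharp=\chi_K(p-1)$ is
congruent to $1$ modulo $p$.
Put
\[ \cM=\BB(K^\sharp\otimes R^\sharp)^{\otimes G}
=(M_n\otimes M_{p^L})^{\otimes G}. \]

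We call the pairs $(g,K)$ and $(g,R)$ the \emph{cells} over $g$, and let
$C(v)$ be the set of cells over $v\Omega^{-1}$.
Let $\mathcal{L}$ be the algebra of finitely supported elements of
$\BB(K\otimes R)^{\otimes G}$.
For a cell $\alpha$ over $v\omega^{-1}$, let
$N_{\alpha,v}\in\mathcal{L}$ be the operator $N_\omega$ of that cell, and
call the corresponding word the $v$-word of $\alpha$.
The operators $\sum_{\alpha\in C(v)}N_{\alpha,v}$ define degrees in
$\mathcal{L}$, with values in $\bigoplus_G\Z$.
An \emph{ordering} is a choice, for each $v$, of a linear order on $C(v)$
in which $(g,K)$ always precedes $(g,R)$.
The following constructions depend on an ordering.

For $\alpha\in C(v)$, let $\Gamma_{\alpha,v}$ be the product of
$(-1)^{N_{\alpha',v}}$ over the cells $\alpha'\in C(v)$ which precede
$\alpha$ and lie over a different element of $G$.
If $x\in\BB(K)$ and $y\in\BB(R)$ have degrees $\mu$ and $\nu$, put
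\[ \iota_g(x\otimes y)=(x\otimes y)^{(g)}\prod_{\omega\in\Omega}
\Gamma_{(g,K),g\omega}^{\mu_\omega}\Gamma_{(g,R),g\omega}^{\nu_\omega}. \]
The signs in this formula are commuting symmetries supported away from
$g$, so $\iota_g:\BB(K\otimes R)\to\mathcal{L}$ is an embedding.
If $g\neq h$, and if $X$ and $Y$ in the ranges of $\iota_g$ and $\iota_h$
have degrees $\mu,\nu\in\bigoplus_G\Z$, then
\begin{equation}\label{twist}
XY=(-1)^{\sum_v\mu_v\nu_v}YX.
\end{equation}
Indeed, for a cell over $g$ and a cell over $h$ in the same $C(v)$,
exactly one of the two occurs in the sign attached to the other.

Next, concatenate the $v$-words of the cells in $C(v)$, in the given
order, into a single word.
The separate words can be recovered from it, because the operators
$N_{\alpha,v}$ record their lengths.
Thus, for finite $X\subset G$, the space
$(K^\sharp\otimes R^\sharp)^{\otimes X}$ is identified with
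\[ \bigoplus_\mu\bigl((K\otimes R)^{\otimes X}\bigr)_\mu\otimes
\bigotimes_{v\in X\Omega}(\C^{p-1})^{\otimes\mu_v}. \]
Let $\ell_{v,j}$ put the letter $j$ in front of the concatenated $v$-word.
For $x\in\mathcal{L}$ supported in $Y$, take
$X\supset Y\Omega\Omega^{-1}$ and define operators on this space by
\[ \Phi(x)=x\otimes1\ \text{ if $x$ has degree $0$},\qquad
\Phi_j(x)=x\otimes\ell_{v,j}\ \text{ if $x$ has degree $\xi_v$}. \]
As elements of $\cM$ they do not depend on $X$.
Indeed, for $w\in Y\Omega$ all cells of $C(w)$ lie over $X$, and for the
other $w$ the $w$-word of every cell is left unchanged.
The map $\Phi$ is a unital $*$-homomorphism on the elements of degree $0$,
and each $\Phi_j$ is a contractive bimodule map over it.
For $x$ of degree $\xi_v$,
\begin{equation}\label{Cuntz}
\Phi_i(x)^*\Phi_j(x)=\delta_{ij}\Phi(x^*x),\qquad
\sum_{j=1}^{p-1}\Phi_j(x)\Phi_j(x)^*=\Phi(xx^*).
\end{equation}
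The second identity holds because $x^*$ vanishes where the concatenated
$v$-word is empty.

Write $\mathbf{1}=(1,\dots,1)\in[0,1]^\Omega$.
For $t\neq\mathbf{1}$ put
\[ c_\omega(t)=(1-t_\omega)\Bigl(\sum_{\omega'}(1-t_{\omega'})^2\Bigr)^{-1/2}, \]
and put $c_\omega(\mathbf{1})=L^{-1/2}$.
Define
\[ a_{v,\omega}=\iota_{v\omega^{-1}}(\rho_\omega(e_{10})),\qquad
z_{v,\omega}=\iota_{v\omega^{-1}}(t_\omega),\qquad
t_{v,\omega}=\Phi(z_{v,\omega}). \]
By \eqref{twist} and Proposition \ref{sparse}, the $z_{v,\omega}$ commute
with each other and with all $a_{w,\omega'}$.
We write $z[v]=(z_{v,\omega})_\omega$ and $t[v]=(t_{v,\omega})_\omega$.
These tuples have finite joint spectrum, so we may define
\[ b_v=\sum_{\omega\in\Omega}a_{v,\omega}\,c_\omega(z[v]). \]

\begin{lem}\label{beta}
For any ordering, there are embeddings $\beta_v:M_p\to\cM$ with
$\beta_v(e_{j0})=\Phi_j(b_v)$ for $1\leq j\leq p-1$.
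Their ranges commute with each other and with all $t_{w,\omega}$.
\end{lem}
\begin{proof}
For fixed $v$, the elements $a_{v,\omega}$ have degree $\xi_v$ and come
from different sites.
By \eqref{twist} they satisfy the canonical anticommutation relations.
As $\sum_\omega c_\omega^2=1$, we get $b_v^2=0$ and
$b_v^*b_v+b_vb_v^*=1$.
By \eqref{Cuntz}, the $\Phi_j(b_v)$ are partial isometries with a common
initial projection, and their final projections add up to its complement.
This defines $\beta_v$.

For $v\neq w$, the element $a_{v,\omega}$ commutes with $a_{w,\omega'}$
and its adjoint.
This follows from Proposition \ref{sparse} (3) if they come from the same
site, and from \eqref{twist} otherwise.
Hence $b_v$ commutes with $b_w$ and $b_w^*$.
Since $\ell_{v,i}$ and $\ell_{w,j}$ act on different words, the ranges of
$\beta_v$ and $\beta_w$ commute.
The last assertion follows from $[b_v,z_{w,\omega}]=0$.
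\end{proof}

Let $\cM_v$ be the $*$-algebra generated by the elements $\Phi(x)$ and
$\Phi_j(x)$, where $x$ has degree $0$ or $\xi_v$ respectively, involves
only $K$-cells, and commutes with every $N_{\alpha,w}$ for $w\neq v$.
The next lemma contains the central estimate.
Its bound is independent of $L$.

\begin{lem}\label{error}
Let $f:[0,1]^\Omega\to[0,1]$ be continuous with $f(\mathbf{1})=0$.
Suppose that in $C(v)$ all $K$-cells precede all $R$-cells.
Then $\cM_v\subset M_n^{\otimes G}$, and there are commuting positive
contractions $\tilde t_{v,\omega}\in\cM_v$ ($\omega\in\Omega$) with
$\|t_{v,\omega}-\tilde t_{v,\omega}\|<\eta$.
If $\eta$ is small enough in terms of $f$, $k$ and $L$, then
\[ \dist\bigl(f(t[v])\beta_v(e_{ab}),\cM_v\bigr)\leq6c/\sqrt k
\qquad(0\leq a,b\leq p-1). \]
\end{lem}
\begin{proof}
A generator of $\cM_v$ leaves the $w$-word of each cell unchanged for
$w\neq v$.
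The letters belonging to the $R$-cells form the final segment of the
concatenated $v$-word, so they are also unchanged, and they have no effect
on the $K$-cells.
This proves the inclusion.

Write $\iota$ for $\iota_{v\omega^{-1}}$ and put
\[ \tilde a_\omega=\iota(\tilde\rho_\omega(e_{10})\otimes1),\qquad
r_\omega=\iota(\tilde d_\omega\otimes e_{10}^{(\omega)}),\qquad
\tilde z_\omega=\iota(\tilde t_\omega\otimes1). \]
By the assumption on the order, $\tilde a_\omega$ involves only $K$-cells.
The same is true of $\tilde z_\omega$, and both commute with
$N_{\alpha,w}$ for $w\neq v$.
The $\tilde z_\omega$ lie at different sites, so we can take
$\tilde t_{v,\omega}=\Phi(\tilde z_\omega)$.

The functions $f_\omega=fc_\omega$ are continuous, $f_\omega$ vanishes
where $t_\omega=1$, and $\sum_\omega f_\omega^2\leq1$.
Put
\[ x_\omega=a_{v,\omega}-\tilde a_\omega-r_\omega,\qquad
X=\sum_\omega x_\omega f_\omega(z[v]),\qquad
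\tilde b=\sum_\omega\tilde a_\omega f_\omega(\tilde z). \]
We write $o(1)$ for terms whose norm tends to zero with $\eta$, for fixed
$f$, $k$ and $L$.
Proposition \ref{sparse} (4) shows that
$z_{v,\omega}-\tilde z_\omega$, $r_\omega(1-z_{v,\omega})$ and
$[x_\omega,z_{v,\omega'}]$ are $o(1)$.
Approximating $f_\omega$ by polynomials divisible by $1-t_\omega$, we see
that
\[ f_\omega(z[v])-f_\omega(\tilde z),\qquad r_\omega f_\omega(z[v]),\qquad
[x_\omega,f_{\omega'}(z[v])] \]
are $o(1)$ as well.
In particular $f(z[v])b_v-\tilde b=X+o(1)$.

The elements $x_\omega$ have degree $\xi_v$ and norm at most $c/\sqrt k$.
By \eqref{twist}, $x_\omega$ anticommutes with $x_{\omega'}^*$ for
$\omega\neq\omega'$.
Therefore
\[ XX^*+X^*X=\sum_\omega f_\omega(z[v])
(x_\omega x_\omega^*+x_\omega^*x_\omega)f_\omega(z[v])+o(1), \]
and the sum on the right has norm at most $2c^2/k$.
For small $\eta$ we conclude that
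\[ \|f(t[v])\beta_v(e_{j0})-\Phi_j(\tilde b)\|\leq2c/\sqrt k
\qquad(1\leq j\leq p-1). \]
This settles the matrix units $e_{j0}$ and $e_{0j}$.
For the others, apply the same estimate to $f^{1/2}$ and use
$e_{ij}=e_{i0}e_{j0}^*$ and $e_{00}=e_{10}^*e_{10}$.
With $\kappa=2c/\sqrt k$, the resulting distance is at most
$\min(1,2\kappa+\kappa^2)\leq3\kappa$.
\end{proof}

The algebra $M_n$ does not embed into $\cZ$, so it will have to be
replaced by a dimension drop algebra.
To prepare for this, we connect the order used in Lemma \ref{error} to
one that gives smaller supports.

\begin{prop}\label{field}
Let $f$ be as in Lemma \ref{error} and let $\eta>0$.
There is $n$ coprime to $p$ such that
$\cM=(M_n\otimes M_{p^L})^{\otimes G}$ has equivariant families of
embeddings $\beta_v:M_p\to\cM$, positive contractions $t_{v,\omega}$
($\omega\in\Omega$) and self-adjoint elements $H_v$ with the following
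properties.
\begin{enumerate}
\item $\beta_v(M_p)$, $t_{v,\omega}$ and $H_v$ are supported in
$v\Omega^{-1}$.
\item The $\beta_v$ have pairwise commuting ranges.
The $t_{v,\omega}$ commute with each other and with all these ranges.
The $H_v$ commute with each other.
\item For each $g$, every point of the joint spectrum of
$(t_{g\omega,\omega})_{\omega\in\Omega}$ has at most $k$ non-zero
coordinates.
\item For $\lambda\in[0,1]^G$ put
$\Delta_\lambda=\prod_w\Ad\exp(\sqrt{-1}\,\lambda_wH_w)$.
For each $v$ there are commuting positive contractions
$\tilde t_{v,\omega}\in M_n^{\otimes G}$ such that, whenever
$\lambda_v=1$,
\[ \|\Delta_\lambda(t_{v,\omega})-\tilde t_{v,\omega}\|<\eta,\qquad
\dist\bigl(\Delta_\lambda(f(t[v])\beta_v(e_{ab})),M_n^{\otimes G}\bigr)
\leq6c/\sqrt k. \]
\end{enumerate}
\end{prop}
\begin{proof}
Decrease $\eta$ so that Lemma \ref{error} applies, and order $\Omega$.
In the \emph{first order} on $C(v)$, list the sites $v\omega^{-1}$
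according to $\omega$, with the two cells over a site adjacent.
In the \emph{second order}, list the $K$-cells and then the $R$-cells,
each according to $\omega$.
Define $\beta_v$ and $t_{v,\omega}$ using the first order everywhere.
These families are equivariant, and Lemma \ref{beta} and Proposition
\ref{sparse} give their properties in (2) and (3).

For the first order we have $\Gamma_{(g,K),w}=\Gamma_{(g,R),w}$, and the
letters belonging to the two cells over $g$ form a segment of the
concatenated $w$-word.
Hence an operator at $g$ whose degree has $w$-th coordinate zero acquires
no signs from $C(w)$ and does not affect the $w$-words at other sites.
This proves (1) for $\beta_v$ and $t_{v,\omega}$.

Define a unitary $T_v$, supported in $v\Omega^{-1}$, as follows.
It concatenates the $v$-words in the first order and cuts the result in
the second order, each cell keeping its word length.
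It then multiplies by
\[ \Sigma_v=\prod(-1)^{N_{\alpha,v}N_{\alpha',v}}, \]
where the product runs over the unordered pairs of cells on which the two
orders disagree.
The $T_v$ commute, since they preserve all lengths and act on different
words.
Let $H_v$ be self-adjoint with spectrum in $(-\pi,\pi]$ and
$T_v=\exp(\sqrt{-1}H_v)$.

Now change the order on a single $C(v)$ from the first to the second.
The two cells of a reversed pair lie over different sites, so each
$\iota_g$ is replaced by $\Ad\Sigma_v\circ\iota_g$.
The maps $\Phi$ and $\Phi_j$ are conjugated by the recutting of the words.
Hence $\Ad T_v\circ\beta_v$ and $\Ad T_v(t_{v,\omega})$ are the objects
associated with the new ordering, and Lemma \ref{error} applies to them.
For $w\neq v$, the algebra $\cM_v$ commutes with $T_w$, because its
generators neither read nor change the $w$-words and preserve their
lengths.
So $\cM_v$ is fixed pointwise by
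$\prod_{w\neq v}\Ad\exp(\sqrt{-1}\,\lambda_wH_w)$, and (4) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equivariant automorphisms}

We now construct the automorphisms required in Lemma \ref{intertwine}.
Proposition \ref{field} gives no control of $\beta_v$ where $t[v]$ is near
$\mathbf{1}$.
By its third assertion this happens only on a sparse set of sites, and
there we shall use Proposition \ref{spread} instead.

\begin{thm}\label{auto}
Let $p\geq2$ and let $B$ be a unital $C^*$-algebra such that $M_p$ embeds
into $B^{\otimes r}$ for some $r$.
For any $\ep>0$ there are $L\in\N$ and an automorphism $\Theta$ of
\[ (B\otimes\cZ\otimes M_{p^L}\otimes M_p)^{\otimes G}, \]
commuting with the shift, such that
\[ \|\Theta(b^{(g)})-b^{(g)}\|\leq\ep,\qquad
\dist\bigl(\Theta(x^{(g)}),(B\otimes\cZ)^{\otimes G}\bigr)\leq\ep \]
for all $g\in G$, all contractions $b\in B$ and all contractions $x$ in
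the last factor $M_p$.
\end{thm}
\begin{proof}
\emph{Step 1: choice of data.}
Choose $\delta>0$ and $k\in\N$ with
\[ 2p^2\bigl(3\delta+12c/\sqrt k\bigr)\leq\ep. \]
Take $\delta'$ from Lemma \ref{stable}, and apply Proposition \ref{spread}
with $\mu=\min(\delta,\delta'/(3k))$ to obtain $m$ and $\psi$.
Let $E_i$ be the conditional expectation on $\cZ\otimes M_p^{\otimes m}$
given by averaging over the unitaries of the $i$-th factor $M_p$.
Then $\|E_i\psi-\psi\|\leq\mu$.

Let $Y\subset[0,1]^m$ be the compact set of points with at most $3k$
non-zero coordinates.
For $y\in Y$, the map
\[ \prod_i\bigl((1-y_i)\id+y_iE_i\bigr)\circ\psi \]
is within $\delta'$ of $\psi$, and its values do not involve the $i$-th
factor when $y_i=1$.
Apply Lemma \ref{stable} to the subalgebra of
$C(Y,\cZ\otimes M_p^{\otimes m})$ defined by this last condition.
We obtain a continuous family of embeddings $(\psi^y)_{y\in Y}$ with
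$\|\psi^y-\psi\|\leq\delta$, such that $\psi^y$ does not involve the
$i$-th factor when $y_i=1$.

Take $\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_m$ as in Lemma
\ref{Sidon}, with $|\Lambda_i|=r$.
Embed the $i$-th factor $M_p$ into $B^{\otimes\Lambda_i}$, place $\cZ$ at
the identity of $G$, and translate by $v$.
This turns $\psi$ and $\psi^y$ into embeddings $\psi_v$ and $\psi_v^y$
with values in $(B\otimes\cZ)^{\otimes G}$.
Choose a finite set $\Omega\supset\Lambda\Lambda^{-1}$ with
$L=|\Omega|>k$.

For $s,t\in[0,1]^\Omega$, let $\underline s$ and $\underline t$ be their
smallest coordinates.
Define weights $u(s,t)$, indexed by $\Omega\sqcup\{+,-\}$, by
$u_\omega=1-s_\omega$ and
\begin{align*}
u_+&=\max(2\underline s-1,0)\,(1-\underline t),\\
u_-&=\max(2\underline s-1,0)\max(2\underline t-1,0).
\end{align*}
They never all vanish, so Lemma \ref{join} gives embeddings
$h_{u(s,t)}$.
Since $u_+(s,\mathbf{1})=0$, the element $h_{u(s,\mathbf{1})}(x)$ does not
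involve the factor $+$.
For a contraction $x$ we expand
\begin{equation}\label{expand}
h_{u(s,t)}(x)=h_{u(s,\mathbf{1})}(x)
+\sum_{a,b}Q_{ab}^{s,x}(t)\,e_{ab}^{(+)},
\end{equation}
where the coefficients do not involve the factor $+$.
The functions $Q^{s,x}_{ab}$ have norm at most $2$, vanish at
$\mathbf{1}$, and form a compact family of continuous matrix valued
functions.
Hence there is a continuous $f:[0,1]^\Omega\to[0,1]$ with
$f(\mathbf{1})=0$ and
\[ \|(1-f)Q^{s,x}_{ab}\|\leq\delta \]
for all $s,x,a,b$.
By polynomial approximation there is also $\eta>0$ such that
\[ \|Q^{s,x}_{ab}(t')-Q^{s,x}_{ab}(t'')\|\leq\delta \]
whenever $t'$ and $t''$ are commuting tuples of positive contractions in
a $C^*$-algebra with $\|t'_\omega-t''_\omega\|<\eta$ for all $\omega$.
Apply Proposition \ref{field} to $f$ and $\eta$.

\emph{Step 2: commuting embeddings with scalar parameters.}
Let $T\subset[0,1]^{G\times\Omega}$ be the joint spectrum of all the
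$t_{v,\omega}$.
For $(s,t)\in[0,1]^G\times T$, write $s[v]=(s_{v\omega^{-1}})_\omega$ and
$t[v]=(t_{v,\omega})_\omega$, and put
\begin{align*}
\kappa_w&=\min\bigl(1,\,2\underline{s[w]},\,2\underline{t[w]}\bigr),\\
y(v)_i&=\max\{\kappa_w\mid w\neq v,\ w\Lambda\cap v\Lambda_i\neq\emptyset\},
\end{align*}
with $\max\emptyset=0$.
Any $w$ occurring here has the form $v\omega$ with $\omega\in\Omega$, and
$\kappa_w>0$ forces $t_{v\omega,\omega}>0$.
By Proposition \ref{field} (3) this happens for at most $k$ elements $w$.
Each of them meets at most three of the sets $v\Lambda_i$.
Thus $y(v)\in Y$.

Put $\mathcal{C}=(B\otimes\cZ\otimes M_p^{\otimes\Omega})^{\otimes G}$.
Define
\[ \varphi_v^{s,t}:M_p\to\mathcal{C}\otimes M_p^{\otimes G} \]
as $h_{u(s[v],t[v])}$ followed by the embedding which sends
\begin{itemize}
\item the factor $\omega$ to the $\omega$-th factor of
$M_p^{\otimes\Omega}$ at the site $v\omega^{-1}$,
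\item the factor $+$ to the $v$-th factor of $M_p^{\otimes G}$,
\item the factor $-$ into $\mathcal{C}$ by $\psi_v^{y(v)}$.
\end{itemize}
This depends continuously on finitely many coordinates of $(s,t)$.

We claim that for fixed $(s,t)$, each copy of $B$ is involved in at most
one $\varphi_v^{s,t}$.
Suppose that the copy at $g$ is involved for both $v$ and $w\neq v$.
Then $u_->0$ for $w$, so $\kappa_w=1$.
Moreover $g\in v\Lambda_i\cap w\Lambda$ for some $i$, so $y(v)_i=1$.
But then $\psi_v^{y(v)}$ does not involve $B^{\otimes v\Lambda_i}$, a
contradiction.
Every other tensor factor is available to only one $v$.
Hence the $\varphi_v^{s,t}$ have pairwise commuting ranges.

\emph{Step 3: boundary conditions.}
The $t_{v,\omega}$ and $\beta_v$ define a unital $*$-homomorphism
$\pi:C(T)\otimes M_p^{\otimes G}\to\cM$.
Put $\lambda(s)_w=\min(1,2\underline{s[w]})$ and
\[ \varphi_v(x)(s)=(\id\otimes\Delta_{\lambda(s)}\pi)
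\bigl(t\mapsto\varphi_v^{s,t}(x)\bigr)\in\mathcal{C}\otimes\cM. \]
This is an equivariant family of finitely supported embeddings, with
commuting ranges, into
\[ \bigl(B\otimes\cZ\otimes C([0,1],M_p^{\otimes\Omega}\otimes M_n)
\otimes M_{p^L}\bigr)^{\otimes G}. \]
We check that the third factor can be replaced by $Z_{p^L,n}$.

If $s_g=1$, then $u_\omega=0$ for $v=g\omega$, so $\varphi_v(x)(s)$ does
not involve $M_p^{\otimes\Omega}$ at $g$.
Suppose $s_g=0$.
If $v\in g\Omega$, then $u_+=u_-=0$ and $\varphi_v(x)(s)\in\mathcal{C}$.
If $v\notin g\Omega$, we use that $\kappa_w=\lambda(s)_w=0$ for all
$w\in g\Omega$.
Thus $\varphi_v(x)(s)$ is built from $\mathcal{C}$ and from $\beta_w$,
$t_{w,\omega}$ and $H_w$ with $w\notin g\Omega$.
By Proposition \ref{field} (1), it does not involve $M_n$ at $g$.
So the boundary conditions hold.

Since $n$ is coprime to $p$, we may embed $\cZ\otimes Z_{p^L,n}$ into
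$\cZ$.
We then regard $\varphi_v$ as taking values in
$(B\otimes\cZ\otimes M_{p^L})^{\otimes G}$.

\emph{Step 4: the distance estimate.}
Fix $s$ and a contraction $x$.
If $\underline{s[v]}\leq1/2$, then $\varphi_v(x)(s)\in\mathcal{C}$.
Otherwise $\lambda(s)_v=1$.
Replacing $\psi_v^{y(v)}$ by $\psi_v$ changes $\varphi_v(x)(s)$ by at most
$p^2\delta$.
After this replacement, the first term of \eqref{expand} contributes an
element of $\mathcal{C}$.
Multiplying the other terms by $f$ costs at most another $p^2\delta$, and
they become
\[ Q_{ab}^{s[v],x}\bigl(\Delta_{\lambda(s)}(t[v])\bigr)\cdot
\Delta_{\lambda(s)}\bigl(f(t[v])\beta_v(e_{ab})\bigr). \]
Here $t[v]$ is again the tuple of operators, and the functions
$Q_{ab}^{s[v],x}$ are regarded as $\mathcal{C}$-valued.
By Proposition \ref{field} (4) and the choice of $\eta$, each such term is
within $\delta+12c/\sqrt k$ of $\mathcal{C}\otimes M_n^{\otimes G}$.
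Therefore
\[ \dist\bigl(\varphi_v(x)(s),\mathcal{C}\otimes M_n^{\otimes G}\bigr)
\leq\ep/2 \]
for every $s$.
Let $E$ be the slice map given by the trace of $M_{p^L}^{\otimes G}$.
It acts pointwise in $s$, so
\begin{equation}\label{close}
\|\varphi_v(x)-E(\varphi_v(x))\|\leq\ep.
\end{equation}

\emph{Step 5: the automorphism.}
In the algebra of the statement, put
\[ S_v=\sum_{a,b}\varphi_v(e_{ab})\otimes e_{ba}^{(v)},\qquad
\Theta=\prod_v\Ad S_v. \]
The $S_v$ form an equivariant family of commuting, finitely supported,
self-adjoint unitaries.
Thus $\Theta$ commutes with the shift and
$\Theta(x^{(v)})=\varphi_v(x)$.
The second assertion now follows from \eqref{close}.

For the first assertion, define $S_v^{s,t}$ in the same way from
$\varphi_v^{s,t}$.
The homomorphisms in Step 3 are the identity on $B^{\otimes G}$.
So it suffices to estimate, at each $(s,t)$, the commutator of $b^{(g)}$
with a finite product of distinct $S_v^{s,t}$.
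By Step 2, at most one factor fails to commute with $b^{(g)}$.
For this factor, $g\in v\Lambda_i$ for some $i$, and
\[ S_v^{s,t}=\sum_{a,a'}z_{aa'}\,\psi_v^{y(v)}(e_{aa'}) \]
with contractions $z_{aa'}$ commuting with $b^{(g)}$.
Each $\psi_v^{y(v)}(e_{aa'})$ is within $\delta+\mu\leq2\delta$ of the
image of $E_i\psi(e_{aa'})$, which commutes with $b^{(g)}$.
Hence $\|\Theta(b^{(g)})-b^{(g)}\|\leq4p^2\delta\leq\ep$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Classification}

We first prove the absorption theorem.
Neither simplicity nor nuclearity of the base is needed.

\begin{thm}\label{main1}
Let $G$ be a countably infinite group, let $A$ be a unital separable
$\cZ$-stable $C^*$-algebra and let $D$ be a UHF algebra of infinite type.
The following are equivalent.
\begin{enumerate}
\item $\sigma^A$ is conjugate to $\sigma^{A\otimes D}$.
\item $A^{\otimes G}\cong A^{\otimes G}\otimes D$.
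\item $D$ embeds unitally into $A^{\otimes G}$.
\end{enumerate}
\end{thm}
\begin{proof}
Since $D^{\otimes G}\cong D$, (1) implies (2), and (2) implies (3).
Assume (3).
We verify the hypothesis of Lemma \ref{intertwine} for
$A^{\otimes G}\subset(A\otimes D)^{\otimes G}$.

Because $A\cong A\otimes\cZ^{\otimes\N}$, there are decompositions
$A=B\otimes\cZ$ with $B\cong A$ in which $B$ almost contains any given
finite set.
Likewise there are decompositions $D=M_p\otimes D'$ with $p\geq2$ and
$D'\cong D$ in which $M_p$ almost contains any given finite set.
We may therefore assume that $\mathcal{F}$ consists of polynomials in
elements $b^{(g)}$ with $b\in B$, and that $\mathcal{G}$ consists of
polynomials in these and in elements $x^{(g)}$ with $x\in M_p$.

By (3) and Lemma \ref{stable}, $M_p$ embeds into $B^{\otimes r}$ for some
$r$.
Apply Theorem \ref{auto} with a tolerance small enough for these finitely
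many polynomials.
As $D$ is of infinite type, we can write $D'=M_{p^L}\otimes D''$.
The automorphism $\Theta$, tensored with the identity of
$(D'')^{\otimes G}$, has the required properties.
\end{proof}

\begin{thm}\label{main2}
Let $G$ be a countably infinite group.
Let $A$ and $B$ be unital separable $\cZ$-stable $C^*$-algebras such that
$A^{\otimes G}$ and $B^{\otimes G}$ are UHF algebras.
The following are equivalent.
\begin{enumerate}
\item $\sigma^A$ and $\sigma^B$ are conjugate.
\item $\sigma^A$ and $\sigma^B$ are cocycle conjugate.
\item $A^{\otimes G}\cong B^{\otimes G}$.
\end{enumerate}
\end{thm}
\begin{proof}
Only the implication from (3) to (1) needs proof.
Put $D=A^{\otimes G}$.
As $G$ is infinite, $D\otimes D\cong D$ and $A\otimes D\cong D$.
By Theorem \ref{main1}, $\sigma^A$ is conjugate to $\sigma^D$.
The same holds for $\sigma^B$.
\end{proof}

Glimm's classification of UHF algebras \cite{Gl} now gives the following.

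\begin{cor}
Let $G$ be a countably infinite group.
\begin{enumerate}
\item For UHF algebras $A$ and $B$, the shifts $\sigma^A$ and $\sigma^B$
are conjugate if and only if the same primes divide the supernatural
numbers of $A$ and $B$.
\item For $m,n\geq2$, the actions $\sigma^{M_m}\otimes\sigma^{\cZ}$ and
$\sigma^{M_n}\otimes\sigma^{\cZ}$ are conjugate if and only if $m$ and $n$
have the same prime divisors.
\end{enumerate}
\end{cor}

\begin{rem}
These conjugacies cannot in general have finite range.
Let $G$ be amenable and let the prime $p$ have finite exponent $a$ in the
UHF algebra $A$.
Suppose that an equivariant embedding $B^{\otimes G}\to A^{\otimes G}$
takes a unital copy of $M_{p^j}$ in $B$ into $A^{\otimes Y}$, with $Y$
finite.
Divisibility in $K_0$ gives $j|X|\leq a|XY|$ for every finite
$X\subset G$, and hence $j\leq a$.
\end{rem}

Finally we include matrix bases.
Define the base entropy by $h(M_n)=\log n$, and $h(A)=\infty$ if $A$ is
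$\cZ$-stable.
If $A^{\otimes G}$ is a UHF algebra, then $A$ is simple and separable.
By W. Winter's theorem \cite{W}, such an $A$ is a matrix algebra or
$\cZ$-stable as soon as it has finite nuclear dimension.

\begin{thm}\label{main3}
Let $G$ be a countably infinite amenable group.
Suppose that $A^{\otimes G}$ and $B^{\otimes G}$ are UHF algebras, and that
each of $A$ and $B$ is a matrix algebra or $\cZ$-stable.
The following are equivalent.
\begin{enumerate}
\item $\sigma^A$ and $\sigma^B$ are conjugate.
\item $A^{\otimes G}\cong B^{\otimes G}$ and $h(A)=h(B)$.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem \ref{main2} shows that (2) implies (1), the case of finite entropy
being trivial.
The converse is the entropy argument of Connes and St\o rmer.
We use the following facts from \cite{CS} about finite dimensional
subalgebras of a II$_1$ factor.
If $N_1,\dots,N_a$ are commuting unital copies of $M_j$, then
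$H(N_1,\dots,N_a)=a\log j$.
If $P_1,\dots,P_a$ lie in a unital copy of $M_d$, then
\[ H(N_1,\dots,N_a)\leq\log d+\sum_iH(N_i\mid P_i). \]
For fixed $N$, the relative entropy $H(N\mid P)$ is arbitrarily small once
the unit ball of $N$ is close enough to $P$ in the trace norm.

Assume (1).
By symmetry it suffices to show that $A=M_n$ implies $h(B)\leq\log n$.
A conjugacy preserves the unique trace, so it identifies the weak closures
of the two systems.
Let $N$ be a unital copy of $M_j$ in the weak closure of the copy of $B$
at the identity.
We can take $j=m$ if $B=M_m$.
We can take any $j$ if $B$ is $\cZ$-stable, since the weak closure of $\cZ$
is a II$_1$ factor.
Given $\ep>0$, choose a finite $Y\subset G$ with
$H(N\mid M_n^{\otimes Y})<\ep$.
Applying the facts above to the translates by a finite set $X$, we get
\[ |X|\log j\leq|XY|\log n+|X|\ep. \]
Amenability gives $j\leq n$, as required.
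\end{proof}

\begin{thebibliography}{WH}

\bibitem[CS]{CS}
A. Connes and E. St\o rmer,
\emph{Entropy for automorphisms of II$_1$ von Neumann algebras},
Acta Math. 134 (1975).

\bibitem[DE]{DE}
M. Dadarlat and S. Eilers,
\emph{On the classification of nuclear $C^*$-algebras},
Proc. London Math. Soc. 85 (2002).

\bibitem[GS]{GS}
J. Gabe and G. Szab\'o,
\emph{The dynamical Kirchberg-Phillips theorem},
Acta Math. 232 (2024).

\bibitem[Ga]{Ga}
E. Gardella,
\emph{A classification theorem for amenable, strongly outer actions},
arXiv:2612.11494.

\bibitem[GL]{GL}
E. Gardella and M. Lupini,
\emph{Actions of rigid groups on UHF-algebras},
J. Funct. Anal. 275 (2018).

\bibitem[Gl]{Gl}
J. Glimm,
\emph{On a certain class of operator algebras},
Trans. Amer. Math. Soc. 95 (1960).

\bibitem[HK]{HK}
N. Higson and G. Kasparov,
\emph{$E$-theory and $KK$-theory for groups which act properly and
isometrically on Hilbert space},
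Invent. Math. 144 (2001).

\bibitem[H]{H}
H. Huang,
\emph{Induced subgraphs of hypercubes and a proof of the Sensitivity
Conjecture},
Ann. of Math. 190 (2019).

\bibitem[JS]{JS}
X. Jiang and H. Su,
\emph{On a simple unital projectionless $C^*$-algebra},
Amer. J. Math. 121 (1999).

\bibitem[JV]{JV}
P. Julg and A. Valette,
\emph{$K$-theoretic amenability for $SL_2(\mathbb{Q}_p)$, and the action
on the associated tree},
J. Funct. Anal. 58 (1984).

\bibitem[KM]{KM}
T. Katsura and H. Matui,
\emph{Classification of uniformly outer actions of $\Z^2$ on UHF algebras},
Adv. Math. 218 (2008); arXiv:0708.4073.

\bibitem[K]{K}
A. Kishimoto,
\emph{The Rohlin property for automorphisms of UHF algebras},
J. Reine Angew. Math. 465 (1995).

\bibitem[MM]{MM}
Z. Maassarani and P. Mathieu,
\emph{The $su(N)$ XX model},
Nuclear Phys. B 517 (1998).

\bibitem[M]{M}
H. Matui,
\emph{$\Z^N$-actions on UHF algebras of infinite type},
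J. Reine Angew. Math. 657 (2011).

\bibitem[N]{N}
H. Nakamura,
\emph{The Rohlin property for $\Z^2$-actions on UHF algebras},
J. Math. Soc. Japan 51 (1999).

\bibitem[NP]{NP}
R. Nicoara and S. Popa,
\emph{Connes-St\o rmer Bernoulli shifts of same entropy are isomorphic},
arXiv:2612.17299.

\bibitem[O1]{O1}
D. Ornstein,
\emph{Bernoulli shifts with the same entropy are isomorphic},
Adv. Math. 4 (1970).

\bibitem[O2]{O2}
D. Ornstein,
\emph{Two Bernoulli shifts with infinite entropy are isomorphic},
Adv. Math. 5 (1970).

\bibitem[R1]{R1}
M. R\o rdam,
\emph{Classification of nuclear, simple $C^*$-algebras},
Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem[R2]{R2}
M. R\o rdam,
\emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras},
Internat. J. Math. 15 (2004).

\bibitem[Se]{Se}
B. Seward,
\emph{Bernoulli shifts with bases of equal entropy are isomorphic},
J. Mod. Dyn. 18 (2022).

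\bibitem[Sz]{Sz}
G. Szab\'o,
\emph{Actions of certain torsion-free elementary amenable groups on
strongly self-absorbing $C^*$-algebras},
Comm. Math. Phys. 371 (2019).

\bibitem[WH]{WH}
Z. Wang and K. R. A. Hazzard,
\emph{Particle exchange statistics beyond fermions and bosons},
Nature 637 (2025); arXiv:2308.05203.

\bibitem[W]{W}
W. Winter,
\emph{Nuclear dimension and $\cZ$-stability of pure $C^*$-algebras},
Invent. Math. 187 (2012).

\end{thebibliography}

\end{document}
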